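\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CA{{\mathcal A}}
\def\CI{{\mathcal I}}
\def\CN{{\mathcal N}}
\def\CS{{\mathcal S}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The wave equation for Grushin operators]
{Sharp $L^p$ estimates for the wave equation of Grushin operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact loss of derivatives in $L^p$ for the wave equation of
$G=-\Delta_x-|x|^{2k}\Delta_y$ on $\R^n\times\R^m$, for all $n,m,k$ and $p$.
With $d=n+m$ it is $(d-1)|1/p-1/2|$, as conjectured by R.~Meyer for $k=m=1$,
except when $n=1$ and $k\ge2$, where it is $(d-2/3)|1/p-1/2|$. For $k=m=1$
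the endpoint estimate holds if and only if $n\ge2$. The proofs rest on wave
packets and on the periodicity of an action operator.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the $L^p$ regularity of waves for the Grushin
operator $G=-\Delta_x-|x|^{2k}\Delta_y$ on $\R^n\times\R^m=\R^d$, where
$n,m,k$ are positive integers. The Fourier transform in $y$ turns $G$ into the
oscillators $H(\omega)=-\Delta+\omega^2|x|^{2k}$, so that
$$F(G)f(x,y)=(2\pi)^{-m}\int_{\R^m}e^{iy\cdot\eta}
F(H(|\eta|))\hat f(x,\eta)\,d\eta .$$
Since $G$ is homogeneous under $(x,y)\mapsto(tx,t^{k+1}y)$, fixed time
estimates for $\partial_t^2u+Gu=0$ reduce to the boundedness of
$$W_s=(1+G)^{-s/2}e^{i\sqrt G},\qquad s\ge0 .$$
Put $\theta=|1/p-1/2|$. For the Laplacian on $\R^d$ and $1<p<\infty$ the
condition is $s\ge(d-1)\theta$, by Miyachi \cite{Mi} and Peral \cite{P}. Let
$$\sigma=\begin{cases}d-\frac23&\text{if } n=1\text{ and }k\ge2,\\
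d-1&\text{otherwise.}\end{cases}$$
Our main result is the following.

\begin{thm}\label{A}
Let $1\le p\le\infty$. Then $W_s$ is bounded on $L^p(\R^d)$ if
$s>\sigma\theta$, and unbounded if $s<\sigma\theta$.
\end{thm}

For $n=m=k=1$ and data supported in a fixed strip $|x|\le C$, the boundedness
is due to Meyer \cite{Me}, who conjectured the exponent $(d-1)\theta$ for
$k=m=1$ and all $n$. Jotsaroop, Sanjay and Thangavelu \cite{JST} treated
functions of that operator as operator valued Fourier multipliers. By this
method Jotsaroop and Thangavelu \cite{JT} proved, for $n\ge2$, that
$\sin\sqrt G/\sqrt G$ is bounded when $\theta<1/(n+2)$, and they predicted
that $n+2$ can be replaced by $n$. For $k=1$ the sharp multiplier theorems of
Martini--Sikora \cite{MSi} and Martini--M\"uller \cite{MM1} give the
boundedness of $W_s$ for $s>d\theta$. The exponent $(d-1)\theta$ has been
reached on Heisenberg groups \cite{MSt}, on groups of Heisenberg type, with the
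endpoint \cite{MSe}, and on M\'etivier groups \cite{MM2}. It is a lower bound
for every sublaplacian \cite{MMN}.

The exceptional value of $\sigma$ bears on a conjecture mentioned in
\cite{MM2}: that the wave exponent is the Euclidean one whenever the sharp
multiplier exponent is $d/2$. The operator
$-\partial_x^2-x^4\partial_y^2$ has multiplier exponent $d/2=1$ by
Dall'Ara--Martini \cite{DM}. By Theorem \ref{A} its waves lose $2/3$ of a
derivative in $L^1$ instead of $1/2$.

We also have two results at the critical exponent.

\begin{thm}\label{B}
Let $n\ge3$, or let $n=2$ and $k=1$. Then $W_s$ with $s=(d-1)\theta$ is bounded
on $L^p(\R^d)$ for $1<p<\infty$.
\end{thm}

\begin{thm}\label{C}
For $G=-\partial_x^2-x^2\partial_y^2$ and $p\ne2$, the operator $W_\theta$ is
unbounded on $L^p(\R^2)$.
\end{thm}

The positive results are proved for $a(\sqrt G)e^{i\sqrt G}$ with $a$ any
symbol of order $-s$. Hence for the operator of \cite{JST,JT}, with $n\ge2$ and
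$1<p<\infty$, the propagator $\sin\sqrt G/\sqrt G$ is bounded in the closed
range $\theta\le1/n$. We do not decide the endpoint in the cases not covered by
Theorems \ref{B} and \ref{C}.

The proofs run as follows. As in \cite{MSt,MSe,MM2} we decompose the joint
spectrum of $G$ and $|D_y|$ and rescale. A piece with $\sqrt G\sim\lambda$
becomes a wave of frequency $N$ which must be followed up to the long time
$T=\lambda/N$. We measure it in an $\ell^1$ norm of wave packet coefficients,
in the spirit of \cite{Sm}. We write $\sqrt G$ as a function of $|D_y|$, of an
infinitesimal rotation, and of an action operator $I$ with periodic classical
flow. Such operators come from spectral theory \cite{W,CdV1}; see \cite{BLR}
for radial oscillators. A decomposition of the type used in \cite{SSS}, made in
these spectral variables, reduces the long time problem to the group $e^{isI}$.
For $n\ge3$ a single rotation suffices because a point mass is an average of
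highest weight vectors.

When $n=1$ and $k\ge2$ we must go up to $T=N^2$, where $e^{isI}$ is no longer
nearly periodic. Here we use the Bohr--Sommerfeld expansion \cite{HR,CdV2}.

\begin{thm}[\cite{HR,CdV2}]\label{BS}
Let $E_0<E_1<\cdots$ be the eigenvalues of $-d^2/dx^2+V$, $V=x^{2k}$, and let
$\mu_j=E_j^{(k+1)/2k}$. As $j\to\infty$,
$$j+\tfrac12\sim\sum_{l\ge0}c_l\,\mu_j^{1-2l},\qquad
c_0=\frac2\pi\int_0^1\sqrt{1-x^{2k}}\,dx .$$
The coefficient $c_1$ is a nonzero multiple of
$\frac d{dE}\oint V''\,dt$ at $E=1$, the integral being taken over the
classical orbit $\xi^2+V=E$.
\end{thm}

By scaling, this integral is a positive multiple of $E^{(k-1)/2k}$. So
$c_1\ne0$ exactly when $k\ge2$, and this is the source of the extra loss.

\section{Wave packets}

In this section $N\ge2$ and $T\ge1$ are parameters, $\omega$ runs over
$J=[2^{-k}N,2N]$, and $\hbar=1/\omega$. Functions and operators may depend on
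$\omega$. Errors in identities between functions are measured in $L^2$,
uniformly in $\omega$. A quantity is \emph{negligible} if it can be made
$O(N^{-M})$ for any given $M$. Constants never depend on $N$ or $T$.

\subsection{Propagation of wave packets}

For $\rho=(q,\xi)\in\R^{2D}$ and $a\in\CS(\R^D)$ define the packet
$$[a]_\rho(x)=e^{i\omega\xi\cdot(x-q)}a(\sqrt\omega(x-q)),
\qquad g_\rho=[e^{-|\cdot|^2/2}]_\rho .$$
For a polynomial $Q$ on $\R^{2D}$, Weyl quantization satisfies
\begin{equation}\label{weyl}
Q^w(x,-i\hbar\nabla)[a]_\rho=
[\,Q(\rho+\hbar^{1/2}\,\cdot\,)^w(x,-i\nabla)a\,]_\rho .
\end{equation}
Let $P=(P_1,P_2)$ be commuting self-adjoint operators which act on $\CS$ as
$h_i^w(x,-i\hbar\nabla)$ plus a constant times $\hbar^2$. Here $h_1,h_2$ are
real polynomials with $\{h_1,h_2\}=0$. Let $\rho$ lie in a compact set and put
$E=h(\rho)\in\R^2$. By \eqref{weyl}, $(P-E)^\alpha[a]_\rho$ is a finite sum of
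terms $\hbar^{j/2}[a_j]_\rho$ with $j\ge|\alpha|$. Taylor's formula and the
spectral theorem therefore give, for $F\in C_c^\infty(\R^2)$,
\begin{equation}\label{taylor}
F(P)[a]_\rho=\sum_{|\alpha|<M}\frac{\partial^\alpha F(E)}{\alpha!}
(P-E)^\alpha[a]_\rho+O(N^{-M/2}).
\end{equation}

The next lemma is a form of the propagation theorem for coherent states
\cite{CR}. We include the proof because we need its last assertion.

\begin{lem}\label{prop}
Let $F\in C_c^\infty(\R^2)$ be real and let $\Phi^s$ be the Hamiltonian flow of
$F\circ h$. Suppose that the orbit $(q,\xi)$ of $\rho$ stays in a fixed compact
set, for times between $0$ and $s$. Put
$$\Lambda=1+|s|+\sup_{|s'|\le|s|}\|d\Phi^{s'}(\rho)\|,\qquad
S=\int_0^s\big(\xi\cdot\dot q-F(E)\big)\,ds' .$$
Then for every $M\ge2$,
$$e^{-is\omega F(P)}[a]_\rho=e^{i\omega S}\sum_{j<M}\hbar^{j/2}
[a_j(s)]_{\Phi^s\rho}+O(\Lambda^{C_M}N^{-M/2}).$$
The $a_j(s)$ do not depend on $\omega$, and each of their Schwartz seminorms is
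at most polynomial in $\Lambda$. If $\Phi^s$ is the identity near $\rho$, then
$a_0(s)=\pm a$ and $a_1(s)=0$.
\end{lem}

\begin{proof}
Along the orbit $h=E$. Let $F_M$ be the Taylor polynomial of $F$ at $E$ of
degree $M+1$. Since $\{h_1,h_2\}=0$, the Weyl symbol of $F_M(P)$ is
$F_M\circ h$ plus $\hbar^2$ times a polynomial. Insert
$u=e^{i\omega S}[b(s)]_{\Phi^s\rho}$ in $i\partial_su=\omega F_M(P)u$ and use
\eqref{weyl}. The terms of order $\omega$ cancel by the choice of $S$, and
those of order $\omega^{1/2}$ by Hamilton's equations. What remains is
$$i\dot b=\sum_{j\ge0}\hbar^{j/2}Q_j(s)^wb ,$$
a finite sum in which the $Q_j(s)$ are polynomials with bounded coefficients.
Moreover $Q_0$ and $Q_1$ are the quadratic and cubic Taylor terms of
$F\circ h$ at $\Phi^s\rho$.

The propagator of $Q_0^w$ is a metaplectic operator belonging to
$L_s=d\Phi^s(\rho)$; see \cite[Chapter 4]{F}. It is unitary and transforms
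$(x,-i\nabla)$ linearly by $L_s$. So it and its inverse are bounded on $\CS$ by
powers of $\Lambda$. Solve successively
$i\dot a_j=\sum_{l\le j}Q_{j-l}^wa_l$, with $a_0(0)=a$ and $a_j(0)=0$ for
$j>0$. By \eqref{taylor}, the sum in the lemma solves
$i\partial_su=\omega F(P)u$ up to $O(\Lambda^CN^{-M/2})$. Duhamel's formula
gives the expansion.

If $\Phi^s$ is the identity near $\rho$, the metaplectic operator at time $s$
is $\pm1$. Thus $a_0(s)=\pm a$ and $a_1(s)=\mp iQ^wa$, where
$Q=\int_0^sQ_1(s')\circ L_{s'}\,ds'$. Variation of constants in Hamilton's
equations shows that the quadratic Taylor term of $\Phi^s$ at $\rho$ is $L_s$
applied to the Hamiltonian vector field of $Q$. This term vanishes and $Q$ is a
homogeneous cubic, so $Q=0$.
\end{proof}

\subsection{Expansion in Gaussians}

For a function $c$ on $J$ let $\|c\|_\CA$ be the infimum of
$\int(1+|t|/T)^m\,d|\mu|(t)$ over the measures with
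$c(\omega)=\int e^{it\omega}d\mu(t)$ on $J$. This is an algebra norm. Let
$J'=[2^{-k-1}N,4N]$. A cutoff, Cauchy--Schwarz and Plancherel give
\begin{equation}\label{bern}
\|c\|_\CA^2\lesssim R\sum_{j\le m+1}\int_{J'}|R^{-j}c^{(j)}(\omega)|^2\,d\omega,
\qquad N^{-1}\le R\le1 .
\end{equation}
In particular smooth functions of $\omega/N$ are bounded in $\CA$. So is
$e^{i\omega S}$ for real $S=O(T)$.

Every tempered distribution has the expansion \cite{F}
\begin{equation}\label{inv}
f=C_D\,\omega^{3D/2}\int_{\R^{2D}}\la f,g_\rho\ra\,g_\rho\,d\rho .
\end{equation}
For a fixed compact set $K\subset\R^{2D}$ we put
$$\CN(f)=N^{3D/2}\int_K\|\la f,g_\rho\ra\|_\CA\,d\rho .$$
An \emph{atom} of radius $R$ is a function of mean zero, supported in a ball of
radius $R$, with $\|f\|_2\le R^{-D/2}$. Let
$$\eps(N,R)=\min\{NR,(NR)^{-1/2}\}+N^{-1/4}.$$
For each $\delta>0$ the sum of $\eps(N,R)^\delta$ over dyadic $N\gtrsim1$ is
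bounded uniformly in $R$.

\begin{lem}\label{atom}
(i) For $\rho\in K$, $\CN([a]_\rho)$ is bounded by a Schwartz seminorm of $a$.

(ii) $\CN(f)\lesssim N^D\|f\|_1$ for finite measures $f$.

(iii) If $D\ge2$ and $f$ is an atom of radius $R$, then
$\CN(f)\lesssim N^D\eps(N,R)$.
\end{lem}

\begin{proof}
A change of variables gives
$\la[a]_\rho,g_{\rho'}\ra=\omega^{-D/2}e^{i\omega\xi\cdot(q'-q)}
\tilde a(\sqrt\omega(\rho'-\rho))$ with $\tilde a\in\CS(\R^{2D})$, which proves
(i). Part (ii) follows from
$\|\la\delta_{x'},g_\rho\ra\|_\CA\lesssim e^{-cN|x'-q|^2}$. In the same way
$\CN(\nabla\delta_{x'})\lesssim N^{D+1}$, which gives (iii) for $R\le1/N$.

Now let $N^{-1}\le R\le N^{-1/2}$, and let $f\in L^2$ be supported in a ball of
radius $R$ about $x'$. Consider
$$c(\omega)=e^{i\omega\xi\cdot(x'-q)}\la f,g_\rho\ra
=\int f(x)e^{-i\omega\xi\cdot(x-x')-\omega|x-q|^2/2}\,dx .$$
Applying $R^{-j}\partial_\omega^j$ multiplies the integrand by a polynomial in
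$\xi$ with coefficients $O((1+N|x-q|^2)^j)$. By Plancherel, the $L^2$ norm of
$R^{-j}c^{(j)}$ over bounded $\xi$ is
$O(N^{-D/2}e^{-cN|x'-q|^2}\|f\|_2)$. Hence \eqref{bern} yields
$$\CN(f)\lesssim N^{D/2}(NR)^{1/2}\|f\|_2=N^D(NR)^{-(D-1)/2}R^{D/2}\|f\|_2 .$$
This proves (iii) in this range. If $R>N^{-1/2}$, cut the atom into pieces of
radius $N^{-1/2}$, apply the last bound to each, and use Cauchy--Schwarz.
\end{proof}

\subsection{Point masses and highest weight vectors}

Let $D=n\ge3$ and $x'=r_0e_1$ with $0<r_0\le C$. Let $\varsigma$ be normalized
surface measure on $|x|=r_0$, let $z=(x_1+ix_2)/r_0$, and let $d_\ell$ be the
dimension of the space of spherical harmonics of degree $\ell$. Define
$$v=\sum_{\ell\ge0}d_\ell\,z^\ell\,\varsigma .$$
Since $z^\ell$ is a spherical harmonic of degree $\ell$, bounded by $1$, this
is a distribution of finite order, uniformly in $r_0$. The average of
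$d_\ell z^\ell$ over the rotations fixing $e_1$ is the zonal reproducing kernel
(Laplace's integral). So the average of $v$ over these rotations is
$\delta_{x'}$. Although $v$ is not a measure, it obeys the same bound.

\begin{lem}\label{hw}
$\CN(v)\lesssim N^n$, uniformly in $r_0$.
\end{lem}

\begin{proof}
Multiply $\la v,g_\rho\ra$, $\rho\in K$, by a smooth cutoff to $\omega\sim N$.
Since $v$ has bounded support and finite order, the inverse Fourier transform
of the product is $O((N|t|)^{-M})$ for $|t|\ge C'$. We may therefore ignore the
weight in $\CA$ and estimate only the $L^1$ norm of this transform.

Put $\varpi(t)=2t^{n-2}/(n-2)!-t^{n-3}/(n-3)!$. Then
$\int_0^\infty\varpi(t)e^{-t}t^\ell\,dt=\ell!\,d_\ell$, so
$v=\int_0^\infty\varpi(t)e^{-t(1-z)}\varsigma\,dt$. Write $u=x-x'$. On the
sphere $1-z=|u|^2/2r_0^2-iu_2/r_0$, and
$$\varsigma=C_nr_0^{1-n}\,\omega\int_\R
e^{i\omega\tau'(u_1+|u|^2/2r_0)}\,d\tau' .$$
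Substituting $t=\omega r_0\tau$ we obtain
\begin{equation}\label{vint}
v=C_n\omega^2r_0^{2-n}\int_0^\infty\!\!\int_\R\varpi(\omega r_0\tau)\,
\gamma_\zeta\,d\tau'd\tau,\qquad
\gamma_\zeta=e^{i\omega(\zeta\cdot u+\alpha|u|^2/2)},
\end{equation}
where $\zeta=\tau'e_1+\tau e_2$ and $\alpha=(\tau'+i\tau)/r_0$. With $B=Nr_0$,
the factor in front of $\gamma_\zeta$ has size
$O(N^n\tau^{n-2}(1+(B\tau)^{-1}))$ in $\CA$.

A Gaussian integration gives
$\la\gamma_\zeta,g_\rho\ra=(2\pi/\omega)^{n/2}(1-i\alpha)^{-n/2}e^{i\omega\Psi}$.
Here $\Psi$ does not depend on $\omega$ and, with $q'=q-x'$ and
$\xi'=\xi-\zeta$,
$$2\im\Psi=\frac{|\xi'-\alpha q'|^2+(|q'|^2+|\xi'|^2)\im\alpha}{|1-i\alpha|^2}.$$
Thus $\gamma_\zeta$ contributes at most a constant times
$$m(\zeta)=N^n|1-i\alpha|^{-n/2}\int_Ke^{-cN\im\Psi}\,d\rho .$$
In each pair $(q'_j,\xi'_j)$ the form $2\im\Psi$ has determinant
$\im\alpha/|1-i\alpha|^2$. Integrating over $\R^{2n}$ we get, for any fixed
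$C_1$,
$$m(\zeta)\lesssim(|1-i\alpha|/\im\alpha)^{n/2}\lesssim\tau^{-n/2}
\qquad\text{if }|\zeta|\le C_1 .$$
Alternatively, use the term $|\xi'-\alpha q'|^2$ to integrate in $\xi$ if
$|\alpha|\le1$, and in $q$ otherwise. This gives the factor $N^{-n/2}$. If
$C_1$ is large and $|\zeta|\ge C_1$, the other term of $\im\Psi$ is
$\gtrsim r_0\tau$ on $K$. Therefore
$$m(\zeta)\lesssim(B/|\zeta|)^{n/2}e^{-cB\tau}
\qquad\text{if }|\zeta|\ge C_1\text{ or }B\tau\le1 .$$
Since $\int|\zeta|^{-n/2}d\tau'=C\tau^{1-n/2}$, we conclude from \eqref{vint}
that
$$N^{-n}\CN(v)\lesssim1+\int_0^{C_1}\tau^{n/2-2}d\tau+
\int_0^\infty(B\tau)^{n/2}\Big(1+\frac1{B\tau}\Big)e^{-cB\tau}\frac{d\tau}\tau .$$
Both integrals are finite because $n>2$, and neither depends on $B$.
\end{proof}

\section{On the boundedness of the wave propagator}

\subsection{Reduction to two propositions}

The control distance of $G$ is doubling, the heat kernel has Gaussian bounds,
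and $\cos t\sqrt G$ propagates with speed one \cite{RS}. By \cite{DOS} and a
dyadic decomposition it follows that for $F\in\CS(\R)$,
\begin{equation}\label{smooth}
\sup_{t>0}\|F(t\sqrt G)\|_{p\to p}\le\text{a Schwartz seminorm of }F,
\qquad1\le p\le\infty .
\end{equation}
By duality we assume from now on that $1\le p<2$.

Choose $\chi\ge0$ in $C_c^\infty(1/2,2)$ with $\sum_j\chi(2^{-j}\tau)=1$ for
$\tau>0$. Choose $\psi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
$\psi(\tau)=\psi_0(\tau)-\psi_0(2^k\tau)$. For a symbol $a$ of order $-s$, the
functions $\lambda^sa(\lambda\tau)\chi(\tau)$ are bounded in $C_c^\infty$. Our
estimates are uniform over such families, and in this section we write $\chi$
for any of them. Up to an operator covered by \eqref{smooth},
$a(\sqrt G)e^{i\sqrt G}$ equals
$$\sum_\lambda\lambda^{-s}e^{i\sqrt G}\chi(\sqrt G/\lambda)
\Big(\psi_0(|D_y|/\lambda)+\sum_T\psi(|D_y|/\lambda T^k)\Big),$$
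where $\lambda$ and $T$ run over $2,4,8,\dots$. Put
$$U_\lambda=e^{i\sqrt G}\chi(\sqrt G/\lambda)\psi_0(|D_y|/\lambda),\qquad
U_{T,N}=e^{iT\sqrt G}\chi(\sqrt G/N)\psi(|D_y|/N).$$
The dilation by $T$ conjugates the term with indices $\lambda,T$ to
$\lambda^{-s}U_{T,\lambda/T}$. The positive results will follow from the next
two propositions.

\begin{prop}\label{ell}
We have $\|U_\lambda\|_{1\to1}\lesssim\lambda^{(d-1)/2}$, and
$\sum_\lambda\lambda^{-(d-1)\theta}U_\lambda$ is bounded on $L^p$ for $p>1$.
\end{prop}

Define $r$, $\kappa$ and $\Gamma$ by the table
$$\begin{array}{c|ccc}
&r&\kappa&\Gamma(s)\\ \hline
k=1&1&\text{any fixed number}\ge2&1\\
k\ge2,\ n=1&1&2&(1+|s|/N)^{1/2}\\
k\ge2,\ n\ge2&2&1&1
\end{array}$$

\begin{prop}\label{main}
(i) $U_{T,N}=0$ unless $N\gtrsim1$, and
$\|U_{T,N}\|_{1\to1}\lesssim N^{d/2}T^{m/2}$.

(ii) If $T\le N^\kappa$, then
$\|U_{T,N}\|_{1\to1}\lesssim N^{(d-1)/2}T^{(m+r-1)/2}\,\Gamma(T)$.

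(iii) If $n\ge2$ and $f$ is an atom of radius $R$ on $\R^n$, then
$$\|U_{T,N}(f\otimes\delta_0)\|_1\lesssim T^CN^{(d-1)/2}\eps(N,R).$$
\end{prop}

\begin{proof}[Proof of the boundedness in Theorem \ref{A}]
Use (ii) for $T\le N^\kappa$ and (i) otherwise, with $\lambda=TN$. For $k=1$ we
get $\|U_{T,N}\|_{1\to1}\lesssim N^{(d-1)/2}T^{m/2+1/(2\kappa)}$, where
$\kappa$ is arbitrary. For $k,n\ge2$ we get $N^{(d-1)/2}T^{(m+1)/2}$. For $n=1$
and $k\ge2$ we get $\lambda^{m/2+1/6}$, because $T/N\le\lambda^{1/3}$ if
$T\le N^2$ and $N\le\lambda^{1/3}$ otherwise. In every case the norm is
$O(\lambda^{\sigma/2+\delta})$ for all $\delta>0$. For each $\lambda$ there are
$O(\log\lambda)$ nonzero terms. Interpolate with $L^2$ and sum.
\end{proof}

For the endpoint we use the following remark. Let $\mathcal H$ be either the
Hardy space $H^1(\R^d)$ or $L^1(\R^m,H^1(\R^n))$. Suppose that operators $B_N$,
$N$ dyadic, satisfy $\|\sum c_NB_N\|_{2\to2}\lesssim\sup|c_N|$ and
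$\sum N^{-(d-1)/2}\|B_Nf\|_1\le L\|f\|_{\mathcal H}$. The complex interpolation
spaces between $\mathcal H$ and $L^2$ are the $L^p$ spaces, by \cite{FS} and
\cite[Theorem 5.1.2]{BL}. Analytic interpolation, applied to the finite sums
$\sum N^{-z(d-1)/2}B_N$, gives
\begin{equation}\label{interp}
\Big\|\sum N^{-(d-1)\theta}B_N\Big\|_{p\to p}\lesssim L^{2\theta},\qquad1<p<2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Under the hypotheses, the bounds just obtained give
$\|U_{T,N}\|_{1\to1}\lesssim T^{-1/4}(TN)^{(d-1)/2}$. A geometric mean with
(iii) shows that for some $\delta>0$ and all atoms $f$,
$$\|U_{T,N}(f\otimes\delta_0)\|_1\lesssim
T^{-1/8}(TN)^{(d-1)/2}\eps(N,R)^\delta .$$
By the atomic decomposition and translation invariance in $y$, we may apply
\eqref{interp} to $B_N=U_{T,N}$, with $\mathcal H=L^1(\R^m,H^1(\R^n))$ and
$L=CT^{(d-1)/2-1/8}$. Thus $\sum_N(TN)^{-(d-1)\theta}U_{T,N}$ has norm
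$O(T^{-\theta/4})$ on $L^p$. Undo the dilations, sum over $T$, and add
Proposition \ref{ell}.
\end{proof}

\subsection{Boundedness of the elliptic part}

Proposition \ref{ell} is essentially the theorem of Seeger, Sogge and Stein
\cite{SSS}. We derive it from Section 2, which gives the uniformity we need.

Tile $\R^d$ by the boxes
$Q=(x_0+[0,1)^n)\times\la x_0\ra^k(y_0+[0,1)^m)$, where $(x_0,y_0)\in\Z^d$ and
$\la x\ra=(1+|x|^2)^{1/2}$. Cut the Fourier transform of the even extension of
$e^{i\tau}\chi(\tau/\lambda)$ smoothly to $[-2,2]$, and cut the convolution
kernel of $\psi_0(|D_y|/\lambda)$ to the unit ball. By \eqref{smooth} this
changes $U_\lambda$ by $O(\lambda^{-M})$ on every $L^p$. By finite propagation
speed, the new operator maps functions on $Q$ to functions on a fixed dilate
$Q^*$. The $Q^*$ have bounded overlap. So it is enough to estimate
$1_{Q^*}U_\lambda\varphi$ uniformly in $Q$, where $\varphi$ is a smooth cutoff
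equal to $1$ on $Q$.

Map $Q$ affinely onto the unit cube and put $\epsilon=\la x_0\ra^{-k}$. Then
$|D_y|$ becomes $\epsilon|D_y|$, and $G$ becomes
\begin{equation}\label{Gp}
G'=-\Delta_x-V(x)\Delta_y,\qquad V(x)=\epsilon^2|x+x_0|^{2k}.
\end{equation}
Uniformly in $x_0$, the polynomial $V$ has bounded coefficients and
$V+\epsilon^2\sim1$ on bounded sets. We use Section 2 with $D=d$, $N=\lambda$,
$T=1$, $P_1=\hbar^2G'$ and $P_2=\hbar^2\epsilon^2|D_y|^2$. Choose $C$ so that
$U_\lambda=U_\lambda\Pi$, where $\Pi=1_{[0,C]}(P_1+P_2)$.

For $\rho$ outside a large ball $K$ we have
$\|\Pi\varphi g_\rho\|_2\lesssim(N\la\rho\ra)^{-M}$. Indeed, interior elliptic
estimates for $P_1+P_2$ give
$\|(1-\hbar^2\Delta)^M\varphi\Pi\|_{2\to2}\lesssim1$, so the norm is always
$O(\la\xi\ra^{-2M})$. For large $q$ it is $O(e^{-cN|q|^2})$. For bounded $q$
and large $\xi$ we have $E=(h_1+h_2)(\rho)\sim|\xi|^2$ and, by \eqref{weyl},
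$\|(P_1+P_2-E)^M\varphi g_\rho\|_2\lesssim N^{-M/2}E^M$. So in that case the
norm is $O(N^{-M/2})$. Geometric means give the claim.

Now expand $f\in L^1$ by \eqref{inv} and apply $U_\lambda\varphi$. Only
$\rho\in K$ matters. Use Taylor's formula for $\varphi$, then \eqref{taylor}
for the spectral cutoffs, then Lemma \ref{prop} for
$e^{i\omega\sqrt{P_1}}$. Up to a negligible error, $U_\lambda\varphi g_\rho$ is
a finite sum of terms $c(\omega)[a]_{\rho'}$, with $c$ bounded in $\CA$ and $a$
bounded in $\CS$. Here $\rho'=(q',\xi')$ is bounded and $h_1(\rho')\sim1$, so
$|\xi'|\sim1$.

The function $U_\lambda\varphi f$ does not depend on $\omega$, so we may
average in $\omega$ against a smooth probability density
$N^{-1}\beta(\omega/N)$ on $J$. The average of $e^{it\omega}[a]_{\rho'}(z)$ is
bounded by
$$C(1+N|t+\xi'\cdot(z-q')|)^{-2}(1+\sqrt N|z-q'|)^{-2d},$$
whose integral in $z$ is $O(N^{-(d+1)/2})$. Hence
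$$\|1_{Q^*}U_\lambda\varphi f\|_1\lesssim N^{-(d+1)/2}\CN(f)+N^{-1}\|f\|_1 .$$
Proposition \ref{ell} now follows from Lemma \ref{atom} and \eqref{interp} with
$\mathcal H=H^1(\R^d)$.

\subsection{Reduction to a wave packet norm}

In the rest of this section $D=n$ and
$$P_1=\hbar^2H(\omega)=-\hbar^2\Delta+|x|^{2k},\qquad h_1=|\xi|^2+|q|^{2k}.$$
Let $\Pi=1_{[c,C]}(P_1)$, where $[c,C]=[1/16,4^{k+1}]$, and let
$K=\{c/2\le h_1\le2C\}$. The projection $\Pi$ has finite rank. For a measure
$f$ on $\R^n$, the Fourier transform in $y$ of $w=U_{T,N}(f\otimes\delta_0)$ is
$$\psi(\omega/N)\chi(\omega\sqrt{P_1}/N)\,e^{iT\omega\sqrt{P_1}}\,\Pi f,
\qquad\omega=|\eta| .$$

\begin{proof}[Proof of Proposition \ref{main}(i)]
The dilation by $\omega^{1/(k+1)}$ conjugates $H(\omega)$ to
$\omega^{2/(k+1)}H(1)$. Thus $H(\omega)\gtrsim\omega^{2/(k+1)}$, which forces
$N\gtrsim1$. As in \cite[Lemma 3.4]{JST}, it also follows that
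$$(k+1)\,\omega\partial_\omega F(H(\omega))
=2H(\omega)F'(H(\omega))+[x\cdot\nabla,F(H(\omega))].$$
Take $F(\tau^2)=e^{iT\tau}\chi(\tau/N)$. Then
$(\omega\partial_\omega)^MF(H(\omega))$ is a combination of operators
$(x\cdot\nabla)^i\Pi F_j(H(\omega))\Pi(x\cdot\nabla)^l$ with $i+j+l\le M$ and
$\|F_j\|_\infty\lesssim(TN)^j$. Since $1+P_1$ is globally elliptic, each
$x^\alpha(\hbar\partial)^\beta\Pi$ is uniformly bounded on $L^2$
\cite[Chapter 8]{DS}. By Sobolev's inequality it has norm $O(N^{n/2})$ from
$L^2$ to $L^\infty$. Hence
$$\|\la x\ra^MF(H(\omega))f\|_2+T^{-M}\|\partial_\omega^MF(H(\omega))f\|_2
\lesssim N^{n/2}\|f\|_1 ,$$
and Plancherel's theorem gives
\begin{equation}\label{loc}
\|(1+|x|+|y|/T)^Mw\|_2\lesssim N^{d/2}\|f\|_1 .
\end{equation}
Now apply Cauchy--Schwarz.
\end{proof}

Part (i) implies (ii) for bounded $N$, and (iii) for bounded $N$ or $T\ge N$.
So we assume from here on that $N$ is large and $T\le N^\kappa$. Put
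$A=d+\kappa$. For a family $u=(u_\omega)_{\omega\in J}$ of distributions define
$$\|u\|_X=\inf\Big\{\sum_j\|c_j\|_\CA+N^A\sup_\omega
\Big\|\Pi\Big(u-\sum_jc_j(\omega)g_{\rho_j}\Big)\Big\|_2\Big\},$$
the infimum being over finite sums with $\rho_j\in K$. This seminorm depends
only on $\Pi u$, and it is invariant under rotations. It satisfies
$$\|cu\|_X\le\|c\|_\CA\|u\|_X,\qquad
\sup_\omega\|\Pi u\|_2\lesssim\|u\|_X\le N^A\sup_\omega\|\Pi u\|_2,$$
and $\|g_\rho\|_X\le1$ for $\rho\in K$. For operators $B=B_\omega$ commuting
with $\Pi$, put $|B|=\sup_\omega\|B\Pi\|_{2\to2}$. The definition gives
\begin{equation}\label{op}
\|B\|_{X\to X}\le\max\Big\{\sup_{\rho\in K}\|Bg_\rho\|_X,|B|\Big\},\qquad
\|B\|_{X\to X}\lesssim N^A|B| .
\end{equation}

All derivatives of $h_1$ of positive order are $O(\la h_1\ra^{1-1/2k})$. So
\eqref{weyl} gives
$\|(P_1-E)^Mg_\rho\|_2\lesssim(N^{-1/2}\la E\ra^{1-1/2k})^M$ for
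$E=h_1(\rho)$. It follows that $\|\Pi g_\rho\|_2\lesssim(N\la\rho\ra)^{-M}$ for
all $M$ and $\rho\notin K$. If $\la u,g_\rho\ra$ is polynomially bounded in $N$
and $\rho$, then \eqref{inv} shows that
\begin{equation}\label{XN}
\|u\|_X\lesssim\CN(u)+N^{-M}.
\end{equation}
In particular $\|[a]_\rho\|_X$ is bounded by a seminorm of $a$ when
$\rho\in K$.

\begin{lem}\label{L1}
If $\|f\|_1\lesssim1$, then
$$\|U_{T,N}(f\otimes\delta_0)\|_1\lesssim
N^{-n/2}(TN)^{(m-1)/2}\|e^{iT\omega\sqrt{P_1}}f\|_X+N^{-1}.$$
\end{lem}

\begin{proof}
By \eqref{loc} we need only integrate over $|x|\le N$, $|y|\le NT$. Decompose
$e^{iT\omega\sqrt{P_1}}f$ as in the definition of $X$. By Cauchy--Schwarz, a
remainder of $L^2$ norm $N^{-A}$ contributes $O(T^{m/2}N^{(d+m)/2-A})$. This is
$O(N^{-n/2}(TN)^{(m-1)/2})$ by the choice of $A$.

By \eqref{taylor}, $\chi(\omega\sqrt{P_1}/N)g_\rho$ is a finite sum of packets
with coefficients bounded in $\CA$, plus a remainder of that kind. For fixed
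$x$, the function $\psi(\omega/N)e^{it\omega}[a]_\rho(x)$ equals
$e^{i\tau\omega}$, with $\tau=t+\xi\cdot(x-q)$, times a bump function of
$\omega/N$ of size $(1+\sqrt N|x-q|)^{-M}$. For a bump function $\beta$, the
inverse Fourier transform of $e^{i\tau|\eta|}\beta(|\eta|/N)$ has norm
$O((1+N|\tau|)^{(m-1)/2})$ in $L^1(\R^m)$; this is the Euclidean wave estimate
\cite{Mi,SSS}. Integrating in $x$, we see that $c(\omega)[a]_\rho$ contributes
$O(N^{-n/2}(TN)^{(m-1)/2}\|c\|_\CA)$.
\end{proof}

\subsection{The action operator}

Let $h_2=|q|^2|\xi|^2-(q\cdot\xi)^2$ be the square of the angular momentum. Off
the origin, $h=(h_1,h_2)$ takes its values in
$$\Sigma=\{(E,b):E>0,\ b\ge0,\ E\ge\inf_{v>0}(b/v+v^k)\}.$$

\begin{lem}\label{action}
There is a smooth real function $\CI(E,b)$ near $\Sigma$, with
$\partial_E\CI>0$, such that the flow of $\CI\circ h$ is $2\pi$-periodic and
$\int_0^{2\pi}(\xi\cdot\dot q-\CI\circ h)\,ds=0$ on every orbit. Moreover
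$\CI(E,0)=c_0E^{(k+1)/2k}$, and $\CI=E/2$ when $k=1$.
\end{lem}

\begin{proof}
Put $Y(v)=Ev-v^{k+1}-b$, so that $(q\cdot\xi)^2=Y(|q|^2)$. For
$(E,b)\in\Sigma$ the polynomial $Y$ has exactly two zeros $v_-\le v_+$ in
$[0,\infty)$, counted with multiplicity. Define
$$\CI(E,b)=\frac i{2\pi}\oint\frac{\sqrt{-Y(v)}}v\,dv .$$
The contour winds once around $[0,v_+]$ and encloses no other zero of $Y$, and
the root is positive to the right of $v_+$. The contour can be kept fixed as
$(E,b)$ varies slightly, so $\CI$ is real analytic near all of $\Sigma$. For
$k=1$ the residue at infinity gives $E/2$. In the interior of $\Sigma$, with
$b=\ell^2$ and $\ell>0$, shrinking the contour gives
$$\CI=\ell+\frac1\pi\int_{v_-}^{v_+}\frac{\sqrt Y}v\,dv,$$
and hence
$$\pi\partial_E\CI=\frac12\int_{v_-}^{v_+}\frac{dv}{\sqrt Y},\qquad
\pi\partial_\ell\CI=\pi-\ell\int_{v_-}^{v_+}\frac{dv}{v\sqrt Y}.$$
Letting $b\to0$ gives the value of $\CI(E,0)$. Since locally
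$Y\le C(v_+-v)(v-v_-)$ on $[v_-,v_+]$, the derivative $\partial_E\CI$ remains
positive on the boundary of $\Sigma$.

Suppose $n\ge2$ and $h(\rho)$ is interior to $\Sigma$. Under the flow of $h_1$
the motion is planar, $v=|q|^2$ satisfies $\dot v=\pm4\sqrt Y$, and the angular
velocity is $2\ell/v$. So $\pi\partial_E\CI$ is the radial period, and in this
time the polar angle grows by $\pi-\pi\partial_\ell\CI$. The flow of
$\sqrt{h_2}$ rotates the same plane with unit speed. Consequently the flow of
$\CI\circ h$ at time $\pi$ sends $\rho$ to $-\rho$. By continuity this holds
for all $\rho\ne0$. The case $n=1$ is the restriction of the case $n=2$ to
$q_2=\xi_2=0$.

Finally, $\CI\circ h$ is homogeneous of degree $k+1$ under
$(q,\xi)\mapsto(tq,t^k\xi)$. Euler's identity becomes
$(k+1)(\xi\cdot\dot q-\CI\circ h)=\frac d{ds}(q\cdot\xi)$, so the integral over
a period vanishes.
\end{proof}

The map $(E,b)\mapsto(\CI,b)$ is a local diffeomorphism, injective on $\Sigma$.
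Hence there is a real $F\in C_c^\infty(\R^2)$ with $\sqrt E=F(\CI(E,b),b)$ near
$\Sigma\cap\{c/2\le E\le2C\}$. We cut $\CI$ off outside a neighbourhood of that
set, so that $\CI\in C_c^\infty(\R^2)$.

Let $P_2=\hbar^2(-\Delta_{S^{n-1}}+(n-2)^2/4)$ for $n\ge2$, and $P_2=0$ for
$n=1$. Its Weyl symbol is $h_2$ plus a constant times $\hbar^2$. On spherical
harmonics of degree $\ell$ we have
$P_1\ge\inf_v(\hbar^2\ell(\ell+n-2)/v+v^k)$, so the joint spectrum of $P$ lies
within $O(\hbar^2)$ of $\Sigma$. The \emph{action operator} is
$I=\omega\,\CI(P)$. For large $N$,
\begin{equation}\label{normal}
\sqrt{P_1}\,\Pi=F(\hbar I,P_2)\,\Pi .
\end{equation}

\begin{lem}\label{growth}
For any fixed $C_1$ and $|s|\le C_1N^\kappa$ we have
$\|e^{isI}\|_{X\to X}\lesssim\Gamma(s)$.
\end{lem}

\begin{proof}
For $|s|\le2\pi$ this follows from Lemma \ref{prop} and \eqref{op}. If $k=1$,
then $e^{2\pi iI}\Pi=(-1)^n\Pi$ and we are done. In general, Lemmas \ref{prop}
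and \ref{action} show that for $s=\pm2\pi$ and $\rho\in K$,
$$e^{isI}g_\rho=\pm g_\rho+\sum_{2\le j<M}\hbar^{j/2}[a_j]_\rho+O(N^{-M/2}).$$
So $\|e^{\pm2\pi iI}\|_{X\to X}\le1+C/N$ by \eqref{op}. Iterating, we find that
$e^{isI}$ is uniformly bounded on $X$ for $|s|\lesssim N$.

It remains to treat $n=1$ and $s=2\pi l$, with $l$ an integer and
$|l|\lesssim N^2$. On the range of $\Pi$ the eigenvalues of $I$ are
$c_0\mu_j\sim N$. Truncating the series of Theorem \ref{BS}, we have
$$e^{2\pi ilI}\Pi=(-1)^l\beta(I/N)e^{-2\pi il\varrho(I)}\Pi$$
up to an operator of negligible norm. Here $\beta\in C_c^\infty(0,\infty)$ and
$|\varrho^{(j)}(\tau)|\lesssim\tau^{-1-j}$ for large $\tau$. The $j$th
derivative of $\beta(\tau/N)e^{-2\pi il\varrho(\tau)}$ is
$O((\Gamma(l)^2/N)^j)$, and $\Gamma(l)^2\lesssim N$. So its Fourier transform
has $L^1$ norm $O(\Gamma(l))$, and the part outside $[-N,N]$ is negligible.
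Fourier inversion, the bound for $|s|\le N$, and \eqref{op} finish the proof.
\end{proof}

\subsection{Long time estimates}

Let $Z_1=\hbar I$ and, when $r=2$, let
$$Z_2=\hbar\Big(-i(x_1\partial_2-x_2\partial_1)+\frac{n-2}2\Big).$$
Write $Z=(Z_1,\dots,Z_r)$. These operators commute with each other and with
$\Pi$, and they are uniformly bounded on the range of $\Pi$. The operator
$e^{is\omega Z_2}$ is a rotation times a constant of modulus one, so it is an
isometry of $X$.

\begin{lem}\label{mult}
If $F_0\in C_c^\infty(\R^r)$ is real, then
$\|e^{iT\omega F_0(Z)}\|_{X\to X}\lesssim T^{r/2}\Gamma(T)$.
\end{lem}

\begin{proof}
By \eqref{op} it suffices to apply the operator to $g_\rho$ with $\rho\in K$.
Let $z_0$ be the value at $\rho$ of the principal symbol of $Z$, and put
$w(z)=(1+N|z-z_0|^2)^2$. Each factor $Z_i-z_{0,i}$ gains $N^{-1/2}$ on packets
at $\rho$, by \eqref{weyl} and \eqref{taylor}. Hence
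$\|w(Z)g_\rho\|_X\lesssim1$.

Let $\beta(z,\omega/N)$ be a cutoff to $|z|\lesssim1$, $\omega\sim N$, equal to
$1$ when $\omega\in J$ and $z$ is in the spectrum of $Z$ on the range of $\Pi$.
Using $(\omega z,\omega)\in\R^{r+1}$ as variables, write
$$\beta(z,\omega/N)\,\frac{e^{iT\omega F_0(z)}}{w(z)}
=\iint e^{i(s\cdot\omega z+t\omega)}\mu(s,t)\,ds\,dt .$$
To estimate $\mu$, take a partition of unity in $z$ at the scale
$(TN)^{-1/2}$, with centres $z_\nu$. On the piece $\nu$, subtract from the
phase the function $T\omega(F_0(z_\nu)+\nabla F_0(z_\nu)\cdot(z-z_\nu))$. It is
linear in $(\omega z,\omega)$ with coefficients $O(T)$. What is left of the
piece is $w(z_\nu)^{-1}$ times a function which is bounded in $C_c^\infty$ in
the linear coordinates $(T/N)^{1/2}(\omega z-\omega z_\nu)$ and $\omega/N$.

So the piece contributes to $\mu$ a Schwartz bump of $L^1$ norm
$O(w(z_\nu)^{-1})$. Its centre is at distance $O(T)$ from the origin, and its
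widths are $O(T(TN)^{-1/2})$. Since $\sum_\nu w(z_\nu)^{-1}\lesssim T^{r/2}$,
we get $\|\mu\|_1\lesssim T^{r/2}$, and the part of $\mu$ where
$|s|+|t|\ge C_1T$ is negligible in $L^1$. Now
$$\Pi e^{iT\omega F_0(Z)}g_\rho=\iint\mu(s,t)\,e^{it\omega}
e^{i\omega s\cdot Z}\,\Pi w(Z)g_\rho\,ds\,dt ,$$
and Lemma \ref{growth} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(ii)]
By Lemma \ref{L1} we have to show that, uniformly in $x'$,
\begin{equation}\label{goal}
\|e^{iT\omega\sqrt{P_1}}\delta_{x'}\|_X\lesssim N^nT^{r/2}\Gamma(T).
\end{equation}
If $k=1$ or $n\le2$, then $\sqrt{P_1}\,\Pi=F_0(Z)\Pi$ for a suitable $F_0$.
Indeed $P_1\Pi=2Z_1\Pi$ for $k=1$, and in \eqref{normal} we have $P_2=0$ for
$n=1$ and $P_2=Z_2^2$ for $n=2$. In these cases \eqref{goal} follows from Lemma
\ref{mult}, \eqref{XN} and Lemma \ref{atom}(ii).

Let $k\ge2$ and $n\ge3$. For large $x'$, $\Pi\delta_{x'}$ is negligible by
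\eqref{XN}. By rotation invariance and continuity we may thus assume that
$x'=r_0e_1$ with $0<r_0\le C$. Then $\delta_{x'}$ is an average of rotations of
the distribution $v$ of Lemma \ref{hw}. On each term $z^\ell\varsigma$ of $v$
we have $P_2=Z_2^2$. Take $F_0(z_1,z_2)=F(z_1,z_2^2)$. By \eqref{normal},
$$\|e^{iT\omega\sqrt{P_1}}\delta_{x'}\|_X\le\|e^{iT\omega\sqrt{P_1}}v\|_X
=\|e^{iT\omega F_0(Z)}v\|_X .$$
Lemmas \ref{mult} and \ref{hw}, with \eqref{XN}, give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(iii)]
The flow of $h_2$ multiplies $q$ and $\xi$ by $e^{2s\Xi}$, where
$\Xi=\xi q^t-q\xi^t$ is a skew matrix conserved by the flows of $h_1$ and
$h_2$. Near $K$, the flow of $\sqrt{h_1}=F(\CI\circ h,h_2)$ at time $s$ is the
periodic flow of $\CI\circ h$ at time $s\partial_1F$, followed by
$e^{2s(\partial_2F)\Xi}$. Its differential is therefore $O(1+|s|)$. Lemma
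\ref{prop} and \eqref{op} give
$\|e^{iT\omega\sqrt{P_1}}\|_{X\to X}\lesssim T^C$. Now use Lemma \ref{L1},
\eqref{XN} and Lemma \ref{atom}(iii).
\end{proof}

\section{On the sharpness of the exponents}

\subsection{The Euclidean lower bound}

The necessity of $s\ge(d-1)\theta$ is known \cite{MMN}, and here it follows at
once by transplantation \cite{KST}. As $|x_0|\to\infty$, the operators $G'$ of
\eqref{Gp} tend to $-\Delta$ on $C_c^\infty(\R^d)$. Hence $F(G')\to F(-\Delta)$
strongly on $L^2$ for bounded continuous $F$. Since $F(G')$ and $F(G)$ have the
same norm on $L^p$, Fatou's lemma transfers a bound for $W_s$ to the Laplacian.
There $s\ge(d-1)\theta$ is necessary \cite{Mi,P}.

\subsection{Waves starting at the origin}

From now on $n=1$. Fix $\beta\in C_c^\infty(-1/2,1/2)$ with $\beta(0)=1$. For
large $N$, $T\ge N^2$, $1\le L\le N$ and $1\le t\le2$, put
$$u_t=e^{itT\sqrt G}\chi(\sqrt G/N)\,\beta\big(L(|D_y|/N-1)\big)\delta_0 .$$
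Let $\Omega_T=\{|x|\le1/8,\ T/C_2\le|y|\le C_2T\}$, where $C_2$ is a large
constant. Both remaining lower bounds come from the following lemma.

\begin{lem}\label{low}
We have $\int_1^2\int_{\Omega_T}|u_t|^2\,dx\,dy\,dt\gtrsim N^d/L$, and
$$|u_t|\lesssim(N/T)^{m/2}N/L\quad\text{on }\Omega_T.$$
If $k\ge2$, $L=1$ and $T=N^2$, then $|u_t|\lesssim(N/T)^{m/2}N^{1/2}$ on
$\Omega_T$.
\end{lem}

\begin{proof}
Let $\phi_j^\omega$ be the real normalized eigenfunctions of $H(\omega)$. The
eigenvalues of $\sqrt{H(\omega)}$ are $\tau_j=(\mu_j^k\omega)^{1/(k+1)}$, and
$\phi_j^\omega(0)=0$ for odd $j$. So
$$u_t=(2\pi)^{-m}\sum_{j\text{ even}}\int e^{iy\cdot\eta+itT\tau_j}
A_j(x,|\eta|)\,d\eta ,$$
$$A_j(x,\omega)=\chi(\tau_j/N)\,\beta(L(\omega/N-1))\,
\phi_j^\omega(x)\phi_j^\omega(0).$$
Only $j\sim N$ occurs. The energy $E=(\mu_j/\omega)^{2k/(k+1)}$ lies in
$[1/9,16]$, so the interval $|x|\le1/8$ stays away from the turning points.
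There the WKB approximation reads
\begin{equation}\label{wkb}
\phi_j^\omega(x)\phi_j^\omega(0)=b(x,E)\cos(\omega S(x,E))+O(1/N),
\end{equation}
uniformly in $x$, where $S=\int_0^x(E-s^{2k})^{1/2}ds$ and $b>0$ is smooth.
Indeed, the Liouville--Green theorem \cite[Chapter 6]{O} gives this with
$\phi_j^\omega(0)^2(1-x^{2k}/E)^{-1/4}$ in place of $b$. The constant is fixed
by the fact that $\int a|\phi_j^\omega|^2$, for $a\in C_c^\infty$, equals the
mean of $a$ over the orbit $h_1=E$ up to $O(1/N)$. This holds because $a$ minus
its mean has the form $\{h_1,a'\}+(h_1-E)a''$. The differential equation and
scaling also give $|(\omega\partial_\omega)^lA_j|\lesssim N^l$ for
$|x|\le1/8$.

The $\tau_j$ have gaps $\gtrsim1$. By Ingham's inequality,
$$\int_1^2\Big|\sum_je^{itT\tau_j}A_j\Big|^2dt\gtrsim\sum_j|A_j|^2 .$$
With Plancherel's theorem and \eqref{wkb}, this gives the lower bound $N^d/L$
for the integral over the whole strip $|x|\le1/8$.

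Substitute $\eta=\mu_j\eta'$. The phase becomes
$T\mu_j(y\cdot\eta'/T+t|\eta'|^{1/(k+1)})$, with $|\eta'|\sim1$. In the part of
the strip outside $\Omega_T$ it is not stationary, and each integration by
parts gains $(T+|y|)^{-1}$. That part is negligible, which proves the first
assertion.

On $\Omega_T$ there is a single critical point $\eta_0$. It is nondegenerate
and independent of $j$, and the critical value is $T\mu_j\Psi$ with
$\Psi=\frac k{k+1}t|\eta_0|^{1/(k+1)}\sim1$. The large parameter is $TN$, and
each derivative of the amplitude costs $N$. So the stationary phase expansion
\cite[Theorem 7.7.5]{H} proceeds in powers of $N/T$, which is at most both
$N^{-1}$ and $T^{-1/2}$. Summing the errors over $j$, we get
\begin{equation}\label{sum}
|u_t|\lesssim\Big(\frac NT\Big)^{m/2}\Big(1+\Big|\sum_{j\text{ even}}
\Big(\frac{\mu_j}N\Big)^{m/2}e^{iT\mu_j\Psi}A_j(x,\mu_j|\eta_0|)\Big|\Big).
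\end{equation}
The sum has $O(N/L)$ nonzero terms, each of them bounded. This proves the
second assertion.

Now let $k\ge2$, $L=1$ and $T=N^2$. At $\omega=\mu_j|\eta_0|$ the energy $E$
does not depend on $j$. By \eqref{wkb}, the sum in \eqref{sum} consists, up to
$O(1)$, of two sums $\sum\tilde\beta(\mu_j/N)e^{i\Theta\mu_j}$. Here
$\tilde\beta$ is a smooth bump and $\Theta=T\Psi\pm|\eta_0|S(x,E)\sim N^2$. By
Theorem \ref{BS},
$$c_0\mu_j=j+\tfrac12-c_0c_1(j+\tfrac12)^{-1}+O(j^{-3}),\qquad c_1\ne0 .$$
Dropping the remainder changes each sum by $O(1)$. The remaining phase has
second derivative in $j$ of size $1/N$. Van der Corput's second derivative test
and summation by parts bound the sums by $CN^{1/2}$.
\end{proof}

We combine the lemma with the inequality
\begin{equation}\label{hold}
\int|u|^p\ge(\sup|u|)^{p-2}\int|u|^2 ,
\end{equation}
taken over $[1,2]\times\Omega_T$. Note also that if $W_s$ is bounded on $L^p$,
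then by dilation so is $(1+t^2G)^{-s/2}e^{it\sqrt G}$, uniformly in $t>0$.

\begin{proof}[End of the proof of Theorem \ref{A}]
Let $k\ge2$, $L=1$ and $T=N^2$, and suppose that $W_s$ is bounded on $L^p$. The
initial value $f=e^{-itT\sqrt G}u_t$ satisfies $\|f\|_1\lesssim1$ by
\eqref{smooth}, and $\|f\|_2\lesssim N^{d/2}$ by \eqref{wkb}. Hence
$\|f\|_p\lesssim N^{d/2-d\theta}$. Using \eqref{smooth} again,
$$\|u_t\|_p\lesssim\|(1+t^2T^2G)^{s/2}f\|_p\lesssim(TN)^sN^{d/2-d\theta}.$$
By Lemma \ref{low} and \eqref{hold}, $\|u_t\|_p\gtrsim N^{d/2}T^{m\theta}$ for
some $t$. Thus $N^{(d+2m)\theta}\lesssim N^{3s}$. Since $m=d-1$, this means
$s\ge(d-\frac23)\theta$.
\end{proof}

\subsection{Failure of the endpoint in the plane}

We now prove Theorem \ref{C}. Let $n=m=k=1$, and suppose that $W_\theta$ is
bounded on $L^p$. For large $\lambda$ put $B=\lambda^{8/5}$. Let $T$ run over
the powers of $2C_2^2$ in $[\lambda^{2/3},\lambda^{3/4}]$, and let
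$\nu\sim\log\lambda$ be their number. Define
$$g_T=\beta\Big(\frac{|D_y|-\lambda T}B\Big)\delta_0\ \text{ on }\R,\qquad
v_{T,t}=e^{it\sqrt G}\chi(\sqrt G/\lambda)(\delta_0\otimes g_T).$$
Then $v_{T,t}(x,y)=T^3u_t(Tx,T^2y)$, with $N=\lambda/T$ and $L=\lambda T/B$.
These values satisfy $T\ge N^2$ and $1\le L\le N$. The sets
$\Omega_T'=\{(x,y):(Tx,T^2y)\in\Omega_T\}$ are disjoint. By Lemma \ref{low}, on
$[1,2]\times\Omega'_T$ we have $|v_{T,t}|\lesssim\lambda^{1/2}B$, and the
integral of $|v_{T,t}|^2$ is $\gtrsim\lambda B$. For independent random signs,
\eqref{hold} gives
$$\mathbb E\int_1^2\Big\|\sum_T\pm v_{T,t}\Big\|_p^p\,dt
\ge\sum_T\int_1^2\!\!\int_{\Omega_T'}|v_{T,t}|^p
\gtrsim\nu\,\lambda^{p/2}B^{p-1}.$$

On the other hand $|g_T(y)|\lesssim B(1+B|y|)^{-2}$ for every $T$, so that
$\mathbb E\|\sum\pm g_T\|_p^p\lesssim\nu^{p/2}B^{p-1}$. The map
$g\mapsto\chi(\sqrt G/\lambda)(\delta_0\otimes g)$ has norm $O(1)$ on $L^1$ by
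\eqref{smooth}. It has norm $O(\lambda^{1/2})$ on $L^2$, because
$|\phi(0)|^2\le\|\phi\|_2\|H(\omega)^{1/2}\phi\|_2$. Its norm on $L^p$ is
therefore $O(\lambda^{1/2-\theta})$. The assumed bound for $W_\theta$ and
\eqref{smooth} now give
$$\mathbb E\Big\|\sum_T\pm v_{T,t}\Big\|_p^p\lesssim
\nu^{p/2}\lambda^{p/2}B^{p-1}.$$
Hence $\nu\lesssim\nu^{p/2}$. As $p<2$, this fails for large $\lambda$, and
Theorem \ref{C} is proved.

\end{document}
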